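\documentclass[11pt,oneside,reqno]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,mathtools,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Lat}{\mathbb{L}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\di}{\,\mathrm{d}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\len}{len}

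\begin{document}

\title{A free boundary problem for the scaling limit of diffusion-limited aggregation with small sticking probability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider random walkers around a growing aggregate in $\Z^d$, $d\ge2$. A walker that is about to enter the aggregate sticks to it with probability $\eps$, and otherwise completes its step and walks on. We show that, on the length scale $1/\eps$, the aggregate has a deterministic limit as $\eps\to0$. This holds for a Poisson cloud of walkers of any density, as in multi-particle DLA, and for walkers released one at a time from infinity, as in the Witten--Sander model. The limit is the unique solution of a supercooled Stefan problem, respectively a Laplacian growth problem, with a reactive boundary condition whose reactivity is the support function of the Eden limit shape. The convergence has a polynomial rate, holds on every finite time horizon and through changes of topology, and allows the aggregate to start from a single site. We represent the growth as first-passage percolation run by the integrated density of walkers, and combine this with a stability theorem which requires no regularity of the lattice interface or of the Eden shape.
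\end{abstract}

\section{Introduction}

We study random walkers on a lattice of dimension $d\geq2$ that interact through the boundary of a growing aggregate. Each time a walker is about to step from a vacant site into the aggregate, it reacts with probability $\eps$. If it reacts, it is removed and the vacant site joins the aggregate. If not, it completes the step. The boundary thus moves only where reactions take place, one site at a time, and its shape determines where the next reactions are likely to occur.

Our main result identifies the scaling limit of this system as $\eps\to0$, in every dimension and for all times. We treat a cloud of walkers that move simultaneously, as well as walkers that arrive one by one from infinity. For $\eps=1$, the second model is diffusion-limited aggregation (DLA). To our knowledge, these are the first scaling limits to be identified for external aggregation of random walkers on $\Z^d$, $d\geq 2$, with an attachment rule that is local and involves no smoothing.

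In the limit, the density of walkers solves the heat equation, or Laplace's equation, with a reactive condition on a free boundary. The boundary advances at a speed proportional to the density on it. The factor of proportionality depends on the orientation of the boundary and is given by first-passage percolation.

\subsection{From a reactive front to a reactive surface}

Our starting point is the work of Fausti and S{\o}jmark \cite{FS26}. They consider diffusing particles on a half-line whose reactions with the boundary cause it to advance, and they show that the mean-field limit is a free boundary problem in which reactions occur at the rate
\begin{equation}\label{eq:factor}
\text{reactivity}\times\text{density at the boundary}.
\end{equation}
Their boundary is a single point. Its position is a functional of the total number of reactions, to which a law of large numbers applies.

In higher dimensions, with a local growth rule, there is no such averaging. Each site is filled by exactly one reaction, so the interface is rough on the scale of the lattice, and this roughness affects the limit. Counting the edges that cross a flat interface with unit normal $\nu$ would suggest the reactivity $|\nu|_1$. We find that \eqref{eq:factor} survives, but with the reactivity
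\begin{equation}\label{eq:H}
H(\nu)=\max\{x\cdot\nu: x\in B_1\},
\end{equation}
where $B_1$ is the limit shape of the Eden model. Two further difficulties are absent on the line. The macroscopic interface can collide with itself, so classical solutions do not suffice. Moreover, protruding parts of the aggregate screen the rest, so there is no comparison principle.

\subsection{Diffusion-limited aggregation and the Eden model}

DLA was introduced by Witten and Sander \cite{WS81}, and its multi-particle version by Rosenstock and Marquardt \cite{RM80}. A sticking probability appears already in \cite{WS83}. Its effect can be guessed as follows. A walker that visits a compact cluster of radius $L$ meets the boundary of order $L$ times. If $L\ll1/\eps$, it is unlikely to stick during the visit, so all boundary edges are about equally likely to grow, as in Eden's model \cite{Ede61}. If $L\gg1/\eps$, screening dominates. This crossover has been studied by non-rigorous methods; see e.g.~\cite{Nag89}. Our results describe the cluster throughout the critical window $L\asymp1/\eps$.

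On the line, multi-particle aggregation is rigorously connected to the supercooled Stefan problem \cite{CS96,DT19}. For $d\ge2$, the known results are of a different kind. They include bounds on the growth rate \cite{Kes87,SS19,Sly16}, and the recent theorem of Dembo and Junge that the number of boundary edges of DLA grows linearly \cite{DJ26}. Closest to our work is that of Nadtochiy, Shkolnikov and Zhang \cite{NSZ24}. They show that limit points of planar multi-particle DLA satisfy the Stefan condition as an inequality, and that the inequality can be strict because of microscopic holes. In our setting, the full family converges and the Stefan condition holds with equality.

Scaling limits are known for internal DLA \cite{GQ00,LP10}, where the interface moves in the stable direction, for certain conformal models of planar growth \cite{NT12,NST24}, and for star-shaped growth by spread-out bumps \cite{DGHS21}.

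\section{Free boundary problem in the scaling limit}\label{sec:main}

We now define the two particle systems and the limiting problem, state the results, and outline the proofs. A parameter $\kappa\in\{0,1\}$ distinguishes the two models throughout.

\subsection{The particle systems}

Let $d\ge2$, $\eps\in(0,1)$ and $\Lat=\eps\Z^d$, so that the mesh equals the sticking probability. A \emph{boundary edge} of a finite set $\sA\subset\Lat$ is a pair $(x,y)$ of neighbours with $x\notin\sA$ and $y\in\sA$. Whenever a walker is about to jump from $x$ to $y$ along a boundary edge of the current aggregate, the edge \emph{fires} with probability $\eps$, independently of everything else. The walker is then removed and $x$ is added to the aggregate. All other jumps are carried out.

\begin{itemize}
\item \emph{Multi-particle model} ($\kappa=1$). Fix $\lambda>0$. The sites of $\Lat$ initially carry independent Poisson($\lambda$) numbers of walkers. Each walker jumps to each neighbouring site at rate $\eps^{-2}$. We write $\sA_t$ for the aggregate and $N_t(x)$ for the number of walkers at $x$ at time $t$.
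\item \emph{Single-particle model} ($\kappa=0$). Given the aggregate $\sA_{[n]}$, start one simple random walk at $z$, condition it to fire an edge, and let $|z|\to\infty$. This yields $\sA_{[n+1]}$. The limit exists because finite sets have a harmonic measure from infinity \cite[Ch.~6]{LL10}.
\end{itemize}

Each site is the centre of a closed cube of side $\eps$. We write $A^\eps_t$ and $A^\eps_{[n]}$ for the unions of the cubes of $\sA_t$ and $\sA_{[n]}$. The initial aggregate consists of the sites whose cubes meet a given seed $K\subset\R^d$.

Next, give the edges of $\Z^d$ independent standard exponential weights, and let $\mathcal T(z,z')$ be the infimum of the weights of the paths from $z$ to $z'$. By the shape theorem \cite{Ric73,ADH17}, there is a norm $\|\cdot\|$ on $\R^d$ such that $\mathcal T(0,z)/\|z\|\to1$ almost surely as $z\to\infty$. Its unit ball is the Eden shape. We only use the following two estimates, valid for $|z|_1>1$ and $r\geq 0$:
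\begin{equation}\label{eq:fpp}
\Prob\bigl(|\mathcal T(0,z)-\E\mathcal T(0,z)|\ge r|z|_1^{1/2}\bigr)\le Ce^{-cr},\qquad
0\le\E\mathcal T(0,z)-\|z\|\le C|z|_1^{1/2}\log|z|_1 .
\end{equation}
The first goes back to Kesten \cite{Kes93} and is contained in \cite[Thm.~1.1]{DHS14}. The second is due to Alexander \cite{Ale97}.

\begin{notation}
Distances, lengths and Lipschitz constants refer to $\|\cdot\|$. We write $B_r(x)$ for closed balls, $B_r=B_r(0)$, $\Lip_R$ for the Lipschitz constant on $B_R$, and $|E|$ for Lebesgue measure. A time subscript denotes evaluation, as in $U_t=U(t,\cdot)$. Finally, $\omega(r):=r\log(e+1/r)$.
\end{notation}

\begin{assumption}[Seed]\label{ass}
The set $K$ is compact, contains $0$, and there is $C_K$ such that
\[
|B_r(x)\cap(K+B_h)\setminus K|\le C_Khr^{d-1}\quad\text{for all }x\in\R^d\text{ and }h,r>0.
\]
\end{assumption}

This holds for finite unions of compact convex sets and closures of bounded Lipschitz domains. In particular, it holds for $K=\{0\}$, for which the aggregate starts from one site.

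\subsection{Free boundary problem}

The limit consists of increasing sets $A_t$ with $A_0=K$ and a density $u$ that is continuous in space. Let $\nu$ be the outer Euclidean unit normal of $A_t$ and $\mathcal V$ its normal velocity. The classical form of the problem is
\begin{equation}\label{eq:classical}
\kappa\,\partial_tu=\Delta u\ \text{ off }\partial A_t,\qquad
[\partial_\nu u]=H(\nu)u=\mathcal V\ \text{ on }\partial A_t,
\end{equation}
where $H$ is given by \eqref{eq:H} and $[\partial_\nu u]$ is the outer minus the inner normal derivative. For $\kappa=1$, we impose $u(0,\cdot)=\lambda$. This is a two-phase supercooled Stefan problem with kinetic undercooling (cf.~\cite{Vis87}), with temperature $-u$. For $\kappa=0$, we only ask that $u$ is positive. The problem is then invariant under changes of time, and the natural parameter is the volume.

For the weak formulation, we express the law $\mathcal V=H(\nu)u$ through reachable sets. Let $u:[0,t^*]\times\R^d\to(0,\infty)$ be Borel, locally bounded and continuous in $x$. A Lipschitz path $\gamma$ is \emph{admissible} if $\gamma_0\in K$ and $\|\dot\gamma_s\|\le u(s,\gamma_s)$ for a.e.~$s$. The \emph{reachable sets} are
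\[
A_t=\{\gamma_t:\gamma\text{ is admissible on }[0,t]\},
\]
and we set $A_t=K$ for $t<0$. We call $u$ a \emph{speed} if $A_{t^*}$ is bounded. In that case, the $A_t$ are compact by the Arzel\`a--Ascoli theorem, and they are increasing and Hausdorff continuous in $t$.

We integrate the remaining conditions in time. Let $P_s=e^{s\Delta}$, with kernel $p_s$. For bounded $f(t,x)$ with bounded support, extended by zero to $t<0$, put
\begin{equation}\label{eq:G}
\G f(t,x):=\int_0^\infty\bigl(P_sf_{t-\kappa s}(x)-(1-\kappa)P_sf_t(0)\bigr)\di s,\qquad\text{so that}\quad(\kappa\partial_t-\Delta)\G f=f.
\end{equation}
For $\kappa=1$, this is the heat potential. For $\kappa=0$, it is the Newtonian potential of $f_t$ (logarithmic if $d=2$), normalised to vanish at the origin.

\begin{defn}[Weak formulation]\label{def:weak}
A weak solution of \eqref{eq:classical} on $[0,t^*]$ is a speed $u$, together with its reachable sets $A$, such that $U_t:=\int_0^tu_s\di s$ and $\chi_t:=\one_{A_t\setminus K}$ satisfy
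\begin{equation}\label{eq:weak}
U(t,x)=c(t)-\G\chi(t,x),\qquad (t,x)\in[0,t^*]\times\R^d,
\end{equation}
where $c(t)=\lambda t$ if $\kappa=1$, and $c(t)=U(t,0)$ if $\kappa=0$.
\end{defn}

Differentiating \eqref{eq:weak} gives $\kappa\partial_tu-\Delta u=-\partial_t\one_{A_t}$, which is the distributional form of the bulk equation and the Stefan condition $[\partial_\nu u]=\mathcal V$.

\subsection{Well-posedness and convergence}

Assumption \ref{ass} is in force from now on. We identify speeds that agree for almost every $t$.

\begin{thm}[Well-posedness]\label{thm:wp}
For $\kappa=1$ and any $\lambda>0$, there is a unique weak solution $(u,A)$ on every interval $[0,t^*]$, and $u$ has a jointly continuous version. For $\kappa=0$, there are weak solutions that reach arbitrarily large volumes, and there is a single family $(\mathcal A_v)_{v\ge0}$ such that every weak solution satisfies $A_t=\mathcal A_{|A_t\setminus K|}$. In both cases,
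\begin{equation}\label{eq:layer}
|B_r(x)\cap(A_t+B_h)\setminus A_t|\le C_0hr^{d-1}\quad\text{for all }x\in\R^d,\ h>0,\ r\le\ell,
\end{equation}
where $C_0$ depends only on $d$ and $C_K$. For $\kappa=1$, the scale $\ell>0$ depends on the data and on $t^*$. For $\kappa=0$, it depends only on $d$ and $C_K$.
\end{thm}

The next two theorems are our main results. We set $\mathcal A_v=K$ for $v<0$.

\begin{thm}[Scaling limit of the multi-particle model]\label{thm:multi}
Let $\kappa=1$, $\lambda>0$, $t_*>0$ and $\varphi\in C_c^\infty(\R^d)$. There is $\beta>0$ such that, for all small $\eps$, the following holds with probability at least $1-\exp(-\eps^{-\beta})$. For all $t\in[0,t_*]$,
\[
A_{t-\eps^\beta}\subset A^\eps_t\subset A_{t+\eps^\beta}
\qquad\text{and}\qquad
\Bigl|\eps^d\sum_{x\in\Lat}N_t(x)\varphi(x)-\int u(t,x)\varphi(x)\di x\Bigr|\le\eps^\beta .
\]
\end{thm}

\begin{thm}[Scaling limit of the single-particle model]\label{thm:single}
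Let $\kappa=0$ and $v_*>0$. There is $\beta>0$ such that, for all small $\eps$, with probability at least $1-\exp(-\eps^{-\beta})$,
\[
\mathcal A_{n\eps^d-\eps^\beta}\subset A^\eps_{[n]}\subset\mathcal A_{n\eps^d+\eps^\beta}\qquad\text{for all }n\le v_*\eps^{-d}.
\]
\end{thm}

The inclusions imply convergence in Hausdorff distance and in measure. They also show that no site remains vacant behind a thin layer at the front.

\begin{rmk}[Crossover]
Take $\kappa=0$ and $K=\{0\}$. The solution constructed in Section \ref{sec:existence} has $u(t,0)=1$ and satisfies \eqref{eq:holder}, so $B_{t(1-C\sqrt t)}\subset A_t\subset B_{t(1+C\sqrt t)}$ for small $t$. Hence the family $\mathcal A_v$ starts out as the Eden shape. For large $v$, the bound \eqref{eq:layer} still holds with the same $\ell$. Whatever branching takes place, the amount of boundary in any ball of radius $\ell$, that is, of order $1/\eps$ lattice spacings, stays bounded.
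\end{rmk}

\begin{rmk}[Scope]
A walker that fails to stick enters the aggregate, so the density diffuses in both phases, as heat does in solidification. This differs from the rule of \cite{FS26} and from a common convention in simulations, where such a walker is reflected. Our theorems do not cover reflection, under which enclosed holes are cut off from the supply of walkers. They also make no claim about fixed $\eps$ as $n\to\infty$.
\end{rmk}

\subsection{Overview of the analysis and related works}

Given the history of the aggregate, each boundary edge fires at a rate proportional to a function $u^\eps$ that solves a linear lattice equation. For $\kappa=1$, this comes from the conditional Poisson structure of the walkers, which Sly used in \cite{Sly16}. The aggregate is therefore a first-passage cluster in which the clock at $x$ is $U^\eps(t,x)=\int_0^tu^\eps(s,x)\di s$. The obvious way forward would be to prove lower bounds and regularity for $u^\eps$ on the rough lattice interface. We avoid this altogether. Summation by parts along a path shows that the growth is controlled by $U^\eps$ and its spatial gradient alone, and $U^\eps$ is the potential of a density that is close to the indicator of the aggregate. Time integration is a classical device for Stefan problems \cite{Duv73}. Here it is applied to the kinetic law as well.

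Section \ref{sec:stability} turns this observation into a deterministic stability theorem. Although the sets obey no comparison principle, a point $x$ belongs to $A_t$ exactly when $U(t,x)$ has reached a certain threshold, and the equation for $U$ is monotone once the thresholds are given. The thresholds, in turn, depend on $\nabla U$ in a way that leads to an Osgood inequality.

The argument needs the bound \eqref{eq:layer} for the limit only. For the Euclidean norm, perimeter bounds for fronts with irregular speeds were obtained from interior cone properties in \cite{BCLM09,CLM11}. In \cite{CLM11}, they yield existence for an eikonal equation coupled to a heat equation with a surface source, for speeds that are bounded below by assumption. We need an arbitrary norm, and we must prove that the speed stays positive. Section \ref{sec:layer} derives \eqref{eq:layer} by iterating an inequality of Kneser type \cite{Kne51} over scales. Section \ref{sec:existence} shows that \eqref{eq:layer} returns the regularity of $\log u$ from which it was derived, which gives global solutions. Finally, Section \ref{sec:lattice} shows that the particle systems are approximate solutions and proves the theorems.

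\section{Reachable sets and the layer estimate}\label{sec:layer}

In this section, $u$ is any speed, with reachable sets $A_t$ and $U_t=\int_0^tu_s\di s$. We write
\[
\rho_t(x)=\dist(x,A_t),\qquad T(x)=\inf\{t\geq 0:x\in A_t\},
\]
so that $A_t=\{T\le t\}$.

\subsection{A Huygens principle}

The first lemma describes the local growth in terms of $U$ alone.

\begin{lemma}[Huygens principle]\label{lem:huygens}
Let $0\le s\le t$, $y\in B_{R-1}$ and $a=U(t,y)-U(s,y)$. Suppose that $\Lip_R(U_q-U_s)\le\zeta$ for all $q\in[s,t]$, and that $a,\zeta\le1/3$. Then
\[
\rho_s(y)\le\frac a{1+\zeta}\quad\Longrightarrow\quad y\in A_t\quad\Longrightarrow\quad\rho_s(y)\le\frac a{1-\zeta}.
\]
\end{lemma}

\begin{proof}
Put $Z_q=U_q-U_s\ge0$. For $s'\in[s,t]$ and a Lipschitz path $\gamma:[s',t]\to B_R$, we claim that
\begin{equation}\label{eq:parts}
\Bigl|\int_{s'}^tu(q,\gamma_q)\di q-Z(t,\gamma_t)+Z(s',\gamma_{s'})\Bigr|\le\zeta\len(\gamma).
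\end{equation}
Indeed, for a partition $(q_i)$ of $[s',t]$, the sum $\sum_i[Z(q_i,\gamma_{q_i})-Z(q_{i-1},\gamma_{q_i})]$ differs from $Z(t,\gamma_t)-Z(s',\gamma_{s'})$ by at most $\zeta\len(\gamma)$. As the mesh vanishes, it tends to the integral by dominated convergence.

For the first implication, start at time $s$ from a point of $A_s$ nearest to $y$, and move straight towards $y$ with $\|\dot\gamma_q\|=u(q,\gamma_q)$. This is possible by Carath\'eodory's theorem. If $y$ has not been reached by time $t$, then the distance $l$ travelled is less than $\rho_s(y)$. Since $Z(t,\gamma_t)\ge a-\zeta(\rho_s(y)-l)$, \eqref{eq:parts} gives $l\ge a-\zeta\rho_s(y)$. Hence $\rho_s(y)>a/(1+\zeta)$.

For the second, take an admissible path with $\gamma_t=y$, and let $s'\ge s$ be minimal such that $\gamma([s',t])\subset B_R$. By \eqref{eq:parts}, the length $l$ of this piece satisfies $l\le a+\zeta l$, so $l\le a/(1-\zeta)<1$. Thus $s'=s$ and $\rho_s(y)\le l$.
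\end{proof}

\subsection{The layer estimate}

We now assume that, for some $\ell\in(0,1]$,
\begin{equation}\label{eq:holder}
u(t,x)\le e^{\sqrt{\|x-y\|/\ell}}\,u(t,y)\qquad\text{whenever }\|x-y\|\le\ell .
\end{equation}
Let $s\le t$, $a=U(t,x)-U(s,x)$ and $r=\rho_s(x)\wedge\ell$. An admissible path is at distance at least $r$ from $x$ at time $s$, and its speed within $B_r(x)$ is at most $e^{\sqrt{r/\ell}}u(\cdot,x)$. Therefore
\begin{equation}\label{eq:rho}
\rho_t(x)\ge r-e^{\sqrt{r/\ell}}a .
\end{equation}
If $\rho_s(x)\le\ell$, moving straight towards $x$ also gives $\rho_t(x)\le(r-e^{-\sqrt{r/\ell}}a)^+$. We extend the distance function into the aggregate by
\[
\psi_t(x):=\rho_t(x)-\int_0^tu(q,x)\one_{A_q}(x)\di q ,
\]
so that $\rho_t=\psi_t^+$. Splitting $[s,t]$ at $T(x)$, the two bounds show that
\begin{equation}\label{eq:psi}
e^{-\sqrt{r/\ell}}a\le\psi_s(x)-\psi_t(x)\le e^{\sqrt{r/\ell}}a\qquad\text{for any }r\text{ with }\rho_s(x)\le r\le\ell .
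\end{equation}

\begin{thm}[Layer estimate]\label{thm:layer}
If \eqref{eq:holder} holds, then so does \eqref{eq:layer}, with the same $\ell$ and with $C_0$ depending only on $d$ and $C_K$.
\end{thm}

\begin{proof}
Assumption \ref{ass} is invariant under dilations, so we may take $\ell=1$. The bound is trivial for $h\ge r$. Fix $t$, a centre $z$ and $0<h_0\le r\le1$. Put $a_*=1\wedge U(t,z)$ and
\[
X(h):=B_{r+h}(z)\cap\{h_0-h<\psi_t\le h_0\}\setminus K,\qquad h\in[h_0,r].
\]
It suffices to show that $|X(h_0)|\le Ch_0r^{d-1}$.

\emph{Step 1: comparison of two scales.} Let $0<L\le a_*/100$, $\vartheta=40L^{3/2}$, and let $n\ge2$ be an integer such that $h':=n(h+\vartheta)\le r\wedge(L/4)$. We claim that
\begin{equation}\label{eq:step}
|X(h)|\le\frac{1+Ch'/L}{n}\,|X(h')| .
\end{equation}
Take $x_0$ such that $E:=X(h)\cap B_L(x_0)$ is non-empty. Then $x_0\in B_3(z)$, so $U(t,x_0)\ge e^{-3}a_*\ge L$, and we may choose $s$ with $U(t,x_0)-U(s,x_0)=L$. On $B_{2L}(x_0)$, the function $U_t-U_s$ lies between $Le^{-\sqrt{2L}}$ and $Le^{\sqrt{2L}}\le2L$, and $\rho_t\le4L$. By \eqref{eq:rho}, $\rho_s\le10L$ there, and \eqref{eq:psi} gives
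\begin{equation}\label{eq:frozen}
|\psi_s-L-\psi_t|\le\vartheta/4\quad\text{on }B_{2L}(x_0).
\end{equation}
Consequently $E\subset\{\rho_s\in J\}$, where $J=[L+h_0-h-\vartheta/4,\,L+h_0+\vartheta/4]\subset[3L/4,\infty)$.

Put $b_j=j(h+\vartheta)$ for $0\le j<n$. The intervals $J-b_j$ are disjoint and lie in $[L/2,\infty)$. Suppose that $j\geq1$, $x\in E$, $\|x-y\|=b_j$ and $\rho_s(y)=\rho_s(x)-b_j$. Then $y\in B_{L+h'}(x_0)\cap B_{r+h'}(z)\setminus K$, and \eqref{eq:frozen} gives $h_0-h'<\psi_t(y)\le h_0$. So $y\in X(h')$. By Lemma \ref{lem:kneser} below, each of the $n$ disjoint sets
\[
X(h')\cap B_{L+h'}(x_0)\cap\{\rho_s\in J-b_j\},\qquad 0\le j<n,
\]
has measure at least $(1-2h'/L)^{d-1}|E|$; for $j=0$, the set simply contains $E$. Thus
\[
n\,|X(h)\cap B_L(x_0)|\le(1+Ch'/L)\,|X(h')\cap B_{L+h'}(x_0)|
\]
for every $x_0\in\R^d$. Integrating in $x_0$ and dividing by $|B_L|$ proves \eqref{eq:step}.

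\emph{Step 2: iteration.} Let $\bar h=c_1(r\wedge a_*^{5/4})$ with $c_1$ a small absolute constant, and define $h_{k+1}=2(h_k+40h_k^{6/5})$. As long as $h_k\le\bar h$, Step 1 applies with $L=h_k^{4/5}$ and $n=2$, and gives
\[
|X(h_k)|/h_k\le(1+Ch_k^{1/5})\,|X(h_{k+1})|/h_{k+1}.
\]
The $h_k$ grow geometrically, so the product of these factors is bounded. It remains to prove that $|X(h)|\le Chr^{d-1}$ for $h_0\vee\bar h\le h\le r$.

\emph{Step 3: the largest scale.} For all $h\in[h_0,r]$, we have
\begin{equation}\label{eq:crude}
|X(h)|\le C\bigl(r\wedge(a_*+h)\bigr)r^{d-1}.
\end{equation}
Indeed, $X(h)\subset B_{2r}(z)$, which suffices if $a_*+h\ge1/100$. Otherwise, \eqref{eq:rho} with $s=0$ also gives $X(h)\subset\{0<\rho_0\le h+e^3a_*\}$, and Assumption \ref{ass} applies.

Choose $c_3\le1/100$ with $40c_3^{3/2}\le c_1$, and let $c_2=c_1\wedge(c_3/16)$. If $h\ge c_2(r\wedge a_*)$, then \eqref{eq:crude} is the required bound. If not, then $\bar h\le h<c_1r$, so $h\ge c_1a_*^{5/4}$. Take $L=c_3a_*$, for which $\vartheta\le h$, and $n=\lfloor(r\wedge(L/4))/(2h)\rfloor\ge2$. By \eqref{eq:step} and \eqref{eq:crude},
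\[
|X(h)|\le\frac{Ch}{r\wedge a_*}\,(r\wedge2a_*)\,r^{d-1}\le Chr^{d-1}.\qedhere
\]
\end{proof}

The following is a local form of Kneser's inequality for parallel sets \cite{Kne51}.

\begin{lemma}\label{lem:kneser}
Let $F\neq\emptyset$ be compact, $\rho=\dist(\cdot,F)$, $0<b<a$, and let $E\subset\{\rho\ge a\}$ be a Borel set. Then any Borel set containing
\[
E_b:=\{y:\|x-y\|=b\text{ and }\rho(y)=\rho(x)-b\text{ for some }x\in E\}
\]
has measure at least $(1-b/a)^{d-1}|E|$.
\end{lemma}

\begin{proof}
By inner regularity, we may take $E$ compact, and then $E_b$ is compact. Suppose first that $F=\{z_1,\dots,z_k\}$. Let $D_i$ be the set of points for which $i$ is the least index of a nearest point of $F$. If $x\in D_i$ and $y\in[z_i,x]$, then
\[
\|y-z_j\|\ge\|x-z_j\|-\|x-y\|\ge\|y-z_i\|,
\]
with strict inequality for $j<i$. So $D_i$ is star-shaped about $z_i$. Moving each point of $E\cap D_i$ a distance $b$ towards $z_i$ maps it injectively into $E_b\cap D_i$. In polar coordinates for $\|\cdot\|$ about $z_i$, this map multiplies the volume element by $(1-b/\rho)^{d-1}$. Summing over $i$ gives the claim.

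In general, take finite sets $F^k\subset F$ that converge to $F$ in Hausdorff distance. The corresponding sets $E^k_b$ eventually lie in any given neighbourhood of $E_b$, so $|E_b|\ge\limsup_k|E_b^k|$.
\end{proof}

\section{Construction of a regular solution}\label{sec:existence}

In this section, we set $\lambda=1$ when $\kappa=0$.

\subsection{Estimates for surface-like sources}

\begin{lemma}[Potential bounds]\label{lem:potential}
Suppose that $\int_{B_r(x)}|f_q|\le h(r\wedge1)^{d-1}$ for all $q\le t$, $x\in\R^d$ and $r>0$. Then $|\G f(t,x)-\G f(t,y)|\le Ch\,\omega(\|x-y\|)$. If also $|f|\le1$, then $|\nabla\G f(t,\cdot)|\le C\omega(h)$.
\end{lemma}

\begin{proof}
Summing the Gaussian kernel over dyadic annuli, we get $|P_sf_q|\le Chs^{-1/2}$ and $|\nabla P_sf_q|\le Ch(s^{-1}\wedge s^{-3/2})$. The first claim follows by splitting \eqref{eq:G} at $s=\|x-y\|^2$. If $|f|\le1$, then also $|\nabla P_sf_q|\le Cs^{-1/2}$, and we split at $s=h^2$.
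\end{proof}

The next result is a converse to Theorem \ref{thm:layer}. What matters is that the same $\ell$ appears in its hypothesis and its conclusion.

\begin{prop}[Harnack estimate]\label{prop:harnack}
Given $C_0,R,t^*>0$, there are $\ell\in(0,1]$ and $m,M>0$ with the following property. Let $V\ge0$ be bounded, piecewise constant in time, and supported in $[0,t^*]\times B_R$, with
\begin{equation}\label{eq:V}
\int_{B_r(x)}V_t\le C_0r^{d-1}\quad\text{for all }t,\ x\text{ and }r\le\ell .
\end{equation}
Then $u=\lambda-\G(Vu)$ has a positive solution that satisfies \eqref{eq:holder}, and $m\le u\le M$ on $[0,t^*]\times B_R$. If $\kappa=1$, then $u\le\lambda$. If $\kappa=0$, then $\ell$ depends only on $C_0$ and $d$.
\end{prop}

\begin{proof}
For $\kappa=1$, let $u$ be the Feynman--Kac solution of $\partial_tu=\Delta u-Vu$, with $u=\lambda$ for $t\le0$. For $\kappa=0$, solve $\Delta u=V_tu$ in large Euclidean balls with constant boundary values, normalised by $u(t,0)=1$. By the elliptic Harnack inequality, a subsequence converges to a positive solution on $\R^d$. The function $u+\G(Vu)$ is harmonic and bounded below by $-C\log(2+\|x\|)$, so it is constant, and equal to $1$.

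By covering, $\int_{B_r(x)}V_t\le C(r^{d-1}+r^d/\ell)$ for all $r>0$. Hence $P_sV_t\le C(s^{-1/2}+\ell^{-1})$. Let $Y$ be a bridge of duration $\tau$ for the Brownian motion with generator $\Delta$. The density of $Y_s$ is a translate of $p_{s(\tau-s)/\tau}$. Whatever the endpoints, we therefore have
\[
\E\int_0^\tau V(t-\kappa s,Y_s)\di s\le k(\tau):=C(\sqrt\tau+\tau/\ell).
\]
The Feynman--Kac formula and Jensen's inequality now give
\begin{equation}\label{eq:sandwich}
e^{-k(\tau)}P_\tau u_{t-\kappa\tau}\le u_t\le P_\tau u_{t-\kappa\tau}.
\end{equation}
We claim that, with $C$ independent of $\ell$ and $V$,
\begin{equation}\label{eq:loggrad}
|\nabla\log P_\tau u_{t-\kappa\tau}|\le C\ell^{-1/4}\tau^{-1/2}\quad\text{for }\tau\le\ell .
\end{equation}
For $\kappa=0$, we have $|\nabla P_\tau u_t|\le C\tau^{-1/2}P_{2\tau}u_t$, while \eqref{eq:sandwich} gives $P_{2\tau}u_t\le e^{k(2\tau)}P_\tau u_t\le CP_\tau u_t$. This proves \eqref{eq:loggrad} with $C=C(C_0,d)$.

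For $\kappa=1$, there is $R'=R'(R,t^*)$ such that $u\ge\lambda/2$ outside $B_{R'}$, because Brownian motion started there is unlikely to hit $B_R$ by time $t^*$. Thus $P_\tau u_{t-\tau}\ge\lambda e^{-C/\tau}$ for $\tau\le1$. Taking $\tau=\sqrt\ell$ in \eqref{eq:sandwich} yields
\begin{equation}\label{eq:lower}
\lambda e^{-\Lambda}\le u\le\lambda,\qquad\Lambda:=C\ell^{-1/2}\geq 1.
\end{equation}
Now split the integral defining $\nabla P_\tau u_{t-\tau}(x)$ at distance $C\sqrt{\Lambda\tau}$ from $x$. The inner part is at most $C\sqrt{\Lambda/\tau}\,P_\tau u_{t-\tau}(x)$. The outer part is at most $\tau^{-1/2}\lambda e^{-\Lambda}\le\tau^{-1/2}P_\tau u_{t-\tau}(x)$. This estimate, of the type in \cite{Ham93}, proves \eqref{eq:loggrad}.

Finally, let $r=\|x-y\|\le\ell$ and $\tau=r\ell^{1/4}$. By \eqref{eq:sandwich} and \eqref{eq:loggrad},
\[
|\log u(t,x)-\log u(t,y)|\le k(\tau)+Cr\ell^{-1/4}\tau^{-1/2}\le C\ell^{1/8}\sqrt{r/\ell}.
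\]
So \eqref{eq:holder} holds once $\ell$ is small. The bounds $m$ and $M$ come from \eqref{eq:lower} if $\kappa=1$, and from \eqref{eq:holder} and $u(t,0)=1$ if $\kappa=0$.
\end{proof}

\subsection{Existence}

\begin{prop}[Regular solutions]\label{prop:exist}
Let $t^*>0$ be given if $\kappa=1$, and $v^*>0$ if $\kappa=0$. There is a weak solution on $[0,t^*]$, where for $\kappa=0$ the time $t^*$ is such that $|A_{t^*}\setminus K|>v^*$, with the following properties. It satisfies \eqref{eq:holder} and \eqref{eq:layer}. For some $R$, which can be taken arbitrarily large, and some $m,M,C>0$,
\begin{gather}
A_{t^*}\subset B_{R-2},\qquad m\le u\le M\ \text{ on }[0,t^*]\times B_R,\label{eq:R1}\\
|B_r(x)\cap A_{t+h}\setminus A_t|\le Ch(r\wedge1)^{d-1},\qquad|A_{t+h}|\ge|A_t|+h^d/C,\label{eq:R2}\\
\Lip_R(U_{t+h}-U_t)\le C\omega(h),\label{eq:R3}
\end{gather}
whenever $0\le t<t+h\le t^*$, $x\in\R^d$ and $r>0$.
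\end{prop}

\begin{proof}
We first note that, for a speed satisfying \eqref{eq:holder} and \eqref{eq:R1}, we have $A_t+B_{mh}\subset A_{t+h}\subset A_t+B_{Mh}$. So \eqref{eq:R2} follows from Theorem \ref{thm:layer} and the Brunn--Minkowski inequality. If \eqref{eq:weak} also holds, then \eqref{eq:R3} follows from Lemma \ref{lem:potential} with $f_q=\chi_q-\chi_{q-h}$.

\emph{Step 1: an approximating scheme.} Take $R$ with $K\subset B_{R-3}$ and, if $\kappa=1$, with $K+B_{\lambda t^*}\subset B_{R-3}$. Let $C_0$ come from Theorem \ref{thm:layer}, and let $\ell,m,M$ come from Proposition \ref{prop:harnack}. For $\delta<\ell$ and $t_k=k\delta^2$, define recursively
\[
V^\delta_t=\delta^{-1}\one_{\{0<\rho^\delta_{t_k}\le\delta\}}\quad\text{for }t\in[t_k,t_{k+1}),\qquad u^\delta=\lambda-\G(V^\delta u^\delta),
\]
where $A^\delta$, $\rho^\delta$ and $T^\delta$ belong to the speed $u^\delta$. If $u^\delta$ satisfies \eqref{eq:holder} before time $t_k$, then Theorem \ref{thm:layer} gives \eqref{eq:V} before time $t_{k+1}$, and Proposition \ref{prop:harnack} gives \eqref{eq:holder} before time $t_{k+1}$. The recursion can thus be continued as long as $A^\delta\subset B_{R-2}$.

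For $\kappa=1$, this covers $[0,t^*]$, since $u^\delta\le\lambda$. For $\kappa=0$, the first time at which $A^\delta$ meets $\partial B_{R-2}$ lies in $[1/M,R/m]$. Along a subsequence, it converges to some $\bar t$, and we set $t^*=\bar t-1/(2M)$. For small $\delta$, the set $A^\delta_{t^*}$ then contains a point of norm at least $R-3$.

\emph{Step 2: convergence of the sets.} By Lemma \ref{lem:potential}, $|u^\delta(t,x)-u^\delta(t,y)|\le C\omega(\|x-y\|)$ uniformly in $\delta$. Along a subsequence, $U^\delta$ therefore converges locally uniformly to some $U$. This modulus, the bounds $m,M$ and \eqref{eq:holder} can all be written as linear inequalities for the time increments of $U^\delta$. They pass to the limit, so $U_t=\int_0^tu_s\di s$ for some $u$ with the same properties. If $\gamma^\delta\to\gamma$ uniformly, approximating $\gamma$ by step functions shows that $u^\delta(\cdot,\gamma^\delta_\cdot)\to u(\cdot,\gamma_\cdot)$ weakly-$*$ in $L^\infty$.

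In particular, limits of admissible paths are admissible. Conversely, a path that is admissible for $u$ solves $\dot\gamma_s=\alpha_su(s,\gamma_s)$ with $\|\alpha_s\|\le1$. The solutions of $\dot\gamma^\delta_s=\alpha_su^\delta(s,\gamma^\delta_s)$ with $\gamma^\delta_0=\gamma_0$ are admissible for $u^\delta$. They converge to $\gamma$, since the limiting equation has a unique solution by Osgood's criterion. Hence $A^\delta_t\to A_t$ in Hausdorff distance, and \eqref{eq:R1} holds.

\emph{Step 3: the field equation.} We have $U^\delta=\lambda t-\G g^\delta$ with $g^\delta_t=\int_0^tV^\delta_su^\delta_s\di s$. For fixed $x$, the set of times $s$ at which $V^\delta_s(x)\neq0$ contains $\{0<\rho^\delta_s(x)\le\delta-M\delta^2\}$ and is contained in
\[
\{0<\rho^\delta_s(x)\le\delta\}\cup[T^\delta(x),T^\delta(x)+\delta^2].
\]
By \eqref{eq:psi}, it follows that $g^\delta\le e^{\sqrt{\delta/\ell}}+M\delta$, and that $g^\delta_t(x)\ge(1-M\delta)e^{-\sqrt{\delta/\ell}}$ if $x\in A^\delta_t$ and $\rho_0(x)>\delta$. Moreover, $g^\delta_t$ vanishes on $K$ and on $\{\rho^\delta_t>\delta\}$. If $T(x)<t$, then $x\in A^\delta_t$ for small $\delta$, by Step 2 and $u^\delta\ge m$. If $x\notin A_t$, then $\rho^\delta_t(x)>\delta$ for small $\delta$. As $\{T=t\}$ is null for $t>0$ by \eqref{eq:R2}, we get $g^\delta_t\to\chi_t$ boundedly and almost everywhere. This proves \eqref{eq:weak}.

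\emph{Step 4: the volume for $\kappa=0$.} Here $\ell$ does not depend on $R$. Given $n$, taking $R$ large ensures that some admissible path ends at distance at least $n+1$ from $K$. For $i=1,\dots,n$, it visits a point $x_i$ with $\rho_0(x_i)=i$, at a time $s_i$ say, and later reaches $\partial B_\ell(x_i)$. By \eqref{eq:holder}, $\int_{s_i}^{t^*}u(q,x_i)\di q\ge\ell/e$, and so $B_{\ell/e^2}(x_i)\subset A_{t^*}\setminus K$. These $n$ balls are disjoint, so the volume exceeds $v^*$ if $n$ is large.
\end{proof}

\section{Stability of the free boundary problem}\label{sec:stability}

Fix a solution $(u,A)$ on $[0,t^*]$ as in Proposition \ref{prop:exist}, and fix $t_*<t^*$. We compare it with pairs that satisfy \eqref{eq:weak} and Lemma \ref{lem:huygens} up to small errors. Below, $c_H\in(0,1/3]$ is a constant that depends only on $d$ and is fixed in Lemma \ref{lem:latticehuygens}.

\begin{defn}[Approximate solution]\label{def:approx}
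A pair $(\tilde U,\tilde A)$ on $[0,t_*]$ is an $\eta$-solution if the following holds, where $\tilde\chi_t=\one_{\tilde A_t\setminus K}$ and $\tilde\rho_t=\dist(\cdot,\tilde A_t)$.
\begin{itemize}
\item[(A0)] The sets $\tilde A_t$ are compact and increasing, $K\subset\tilde A_0\subset K+B_\eta$, and each point of $\tilde A_t$ is joined to $\tilde A_0$ by a path in $\tilde A_t$. The map $t\mapsto\tilde U_t\in W^{1,\infty}(B_R)$ is continuous and non-decreasing, with $\tilde U_0=0$.
\item[(A1)] Put $\tilde c(t)=\lambda t$ if $\kappa=1$, and $\tilde c(t)=\tilde U(t,0)$ if $\kappa=0$. Whenever $\tilde A_t\subset B_{R-2}$, the function $\tilde U_t-\tilde c(t)+\G\tilde\chi(t,\cdot)$ is bounded by $\eta$ and $\eta$-Lipschitz on $B_R$, and, if $\kappa=0$, also $\bigl||\tilde A_t|-|A_t|\bigr|\le\eta^d$.
\item[(A2)] Let $s\le t$, $y\in B_{R-1}$, $\tilde a=\tilde U(t,y)-\tilde U(s,y)$ and $\zeta=\sup_{q\in[s,t]}\Lip_R(\tilde U_q-\tilde U_s)$. If $\tilde a,\zeta\le c_H$, then, with $\theta=\zeta\tilde a/c_H+\eta$,
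\[
\tilde\rho_s(y)\le\tilde a-\theta\quad\Longrightarrow\quad y\in\tilde A_t\quad\Longrightarrow\quad\tilde\rho_s(y)\le\tilde a+\theta .
\]
\end{itemize}
\end{defn}

The definition asks for no bounds on $\partial_t\tilde U$ and no regularity of $\partial\tilde A_t$.

\begin{thm}[Stability]\label{thm:stability}
There are $\beta,\eta_0>0$ such that every $\eta$-solution with $\eta\le\eta_0$ satisfies
\[
A_{t-\eta^\beta}\subset\tilde A_t\subset A_{t+\eta^\beta}\quad\text{and}\quad\sup_{B_R}|\tilde U_t-U_t|\le\eta^\beta\qquad\text{for all }t\in[0,t_*].
\]
\end{thm}

\begin{proof}
We shall choose constants $C_1$, then $D$, and then $\eta_0$. Let $\sigma$ solve $\sigma'=D\omega(\sigma)$ with $\sigma(0)=\sqrt\eta$. Since $\omega(r)\le2r\log(1/r)$ for $r\le1/e$, we have
\begin{equation}\label{eq:sigma}
\sigma(t)\le\eta^{\exp(-2Dt_*)/2}\quad\text{on }[0,t_*]
\end{equation}
for small $\eta$. Put $W=\tilde U-U$, and let $t_1\le t_*$ be maximal such that
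\begin{equation}\label{eq:boot}
\sup_{B_R}|W_q|\le2\sigma(q)\quad\text{and}\quad\Lip_R(W_q)\le C_1\omega(\sigma(q))\qquad\text{for all }q\le t_1.
\end{equation}
We show that both inequalities are strict on $[0,t_1]$, so that $t_1=t_*$ by continuity.

In this proof, $T$ denotes the arrival time truncated at $t^*$. By \eqref{eq:R1}, it is $1/m$-Lipschitz on $B_R$, and $T(x)<t^*$ implies $x\in B_{R-2}$. For $x\in B_R$, define
\begin{equation}\label{eq:Phi}
\Phi_t(x):=U(T(x),x)-\tilde U(t,x)=\int_t^{T(x)}u(q,x)\di q-W(t,x).
\end{equation}
By \eqref{eq:boot}, for $q\le t_1$,
\begin{equation}\label{eq:PhiT}
\Phi_q(x)\le\sigma(q)\ \Rightarrow\ T(x)\le q+\tfrac3m\sigma(q),\qquad
\Phi_q(x)\ge-\sigma(q)\ \Rightarrow\ T(x)\ge q-\tfrac3m\sigma(q).
\end{equation}

\emph{Step 1: the thresholds.} We claim that, if $D$ is large enough in terms of $C_1$, then
\begin{equation}\label{eq:incl}
\{x\in B_R:\Phi_t(x)<-\sigma(t)\}\subset\tilde A_t\subset\{x\in B_R:\Phi_t(x)\le\sigma(t)\}\qquad\text{for }t\le t_1.
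\end{equation}
At $t=0$, this holds even with $\sigma(0)/2$ in place of $\sigma(0)$, because $\Phi_0\ge0$, and $\Phi_0\le M\eta/m$ on $\tilde A_0$. Now fix $t>0$, and write $\sigma=\sigma(t)$ and $s=(t-\sigma)^+$. Let $\sigma_-=\sigma(s)$ if $s>0$, and $\sigma_-=\sigma(0)/2$ if $s=0$. By induction over time intervals of length $\sigma(0)$, we may assume that \eqref{eq:incl} holds at time $s$ with the threshold $\sigma_-$. For small $\eta$, we have $D\omega(\sigma)\le1/2$ and hence $\sigma(s)\ge\sigma/2$. In both cases, it follows that
\begin{equation}\label{eq:gain}
\sigma-\sigma_-\ge\tfrac12D\sigma\omega(\sigma).
\end{equation}
In this step, constants may depend on $C_1$ but not on $D$. For $y\in B_{R-1}$, \eqref{eq:R3} and \eqref{eq:boot} show that the quantities in (A2) satisfy
\[
\tilde a=\Phi_s(y)-\Phi_t(y)\le(M+4)\sigma,\qquad\zeta\le C\omega(\sigma),\qquad\theta\le C\sigma\omega(\sigma),
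\]
where we used $\eta\le\sigma^2$. So (A2) applies on $[s,t]$. We also use Lemma \ref{lem:slope} below, which says that $\Phi_s$ has slope one near the front, up to errors of order $\sigma\omega(\sigma)$.

Suppose that $y\in\tilde A_t\cap B_{R-1}$ and $\Phi_t(y)>\sigma$. By (A2), there is $x\in\tilde A_s$ with $\|x-y\|\le\tilde a+\theta$, and $\Phi_s(x)\le\sigma_-$. By \eqref{eq:PhiT}, $T(x)\le s+C\sigma$ and $T(y)\ge t-C\sigma$. As $T$ is Lipschitz, $|T(y)-s|\le C\sigma$. Lemma \ref{lem:slope}(i) gives
\[
\Phi_t(y)=\Phi_s(y)-\tilde a\le\Phi_s(x)+\|x-y\|-\tilde a+C\sigma\omega(\sigma)\le\sigma_-+C\sigma\omega(\sigma).
\]
For large $D$, this contradicts \eqref{eq:gain}. Thus $\Phi_t\le\sigma$ on $\tilde A_t\cap B_{R-1}$, and this set lies in $B_{R-2}$ by \eqref{eq:PhiT}. By the connectedness in (A0), it is all of $\tilde A_t$. This proves the second inclusion.

Next, suppose that $y\in B_R\setminus\tilde A_t$ and $\Phi_t(y)<-\sigma$. Since $y\notin\tilde A_s$, we have $\Phi_s(y)\ge-\sigma_-$. By \eqref{eq:PhiT}, $|T(y)-s|\le C\sigma$ and $y\in B_{R-2}$. Moreover, $\tilde a>\sigma-\sigma_->\theta$ for large $D$. Lemma \ref{lem:slope}(ii) with $r=\tilde a-\theta$ gives $x\in B_r(y)$ such that either $x\in K$ or
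\[
\Phi_s(x)\le\Phi_s(y)-r+C\sigma\omega(\sigma)=\Phi_t(y)+\theta+C\sigma\omega(\sigma)<-\sigma_-,
\]
again by \eqref{eq:gain}. In both cases $x\in\tilde A_s$, so $y\in\tilde A_t$ by (A2). This contradiction proves \eqref{eq:incl}.

\emph{Step 2: the gradient.} Fix $t\le t_1$, and let $\sigma=\sigma(t)$ and $h=4\sigma/m$. By \eqref{eq:PhiT} and \eqref{eq:incl},
\begin{equation}\label{eq:sets}
A_{q-h}\subset\tilde A_q\subset A_{q+h}\subset B_{R-2}\qquad\text{for }q\le t.
\end{equation}
So $f:=\tilde\chi-\chi$ satisfies $|f_q|\le\one_{A_{q+h}\setminus A_{q-h}}$. By (A1), \eqref{eq:R2} and Lemma \ref{lem:potential}, we get $\Lip_R(W_t)\le C_2\omega(\sigma)$, where $C_2$ depends on neither $C_1$ nor $D$. We choose $C_1=2C_2$.

\emph{Step 3: the maximum principle.} If $f_q(x)<0$, then $x\in A_q\setminus\tilde A_q$, so $T(x)\le q$ and $\Phi_q(x)\ge-\sigma(q)$. By \eqref{eq:Phi}, this gives $W_q(x)\le\sigma(q)$. Arguing in the same way when $f_q(x)>0$, we obtain
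\begin{equation}\label{eq:sign}
W_q\le\sigma\ \text{ on }\{f_q<0\},\qquad W_q\ge-\sigma\ \text{ on }\{f_q>0\},\qquad\text{for }q\le t.
\end{equation}

Let $\kappa=1$ and $w=-\G f$. Then $w$ is continuous, vanishes at time zero and at spatial infinity, and solves $(\partial_t-\Delta)w=-f$. By (A1), $|w-W|\le\eta$ on $[0,t]\times B_R$. By \eqref{eq:sign}, $w$ is subcaloric on $\{w>\sigma+\eta\}$ up to time $t$, so this set is empty by the maximum principle. The same applies to $-w$. Hence $|W_t|\le\sigma+2\eta<2\sigma$ on $B_R$.

Let $\kappa=0$. Multiply the positive or the negative part of $f_t$ by a constant in $[0,1]$ to obtain $\hat f$ with $\int\hat f=0$. Then $|f_t-\hat f|\le1$, and $\int|f_t-\hat f|\le\eta^d$ by (A1). Since the kernel of $\nabla\G$ is $O(\|x\|^{1-d})$, we get $|\nabla\G(f_t-\hat f)|\le C\eta$. Thus $w:=W(t,0)-\G\hat f$ satisfies $\Delta w=\hat f$ on $\R^d$ and $|w-W_t|\le C\eta\le\sigma/4$ on $B_R$. Because $\int\hat f=0$, the function $w$ has a limit at infinity, which equals its mean over all large Euclidean spheres. So $w$ attains its maximum and its minimum.

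Suppose that $\max w>3\sigma/2$. By \eqref{eq:sign}, $w$ is subharmonic near each maximum point, so it is constant. Then $W_t>5\sigma/4$ on $B_R$, and \eqref{eq:incl} gives $\tilde A_t\supset A_{t+\sigma/(4M)}$. By \eqref{eq:R2}, $|\tilde A_t|-|A_t|\ge\sigma^d/C$. As $\sigma\ge\sqrt\eta$, this contradicts (A1). Likewise, if $\min w<-3\sigma/2$, then $W_t<-5\sigma/4$ on $B_R$. In that case, \eqref{eq:incl} gives $0\le T<t-\sigma/(4M)$ on $\tilde A_t$, and so $|A_t|-|\tilde A_t|\ge\sigma^d/C$, which is again impossible. Hence $|W_t|\le7\sigma/4$ on $B_R$.

We conclude that $t_1=t_*$. The theorem now follows from \eqref{eq:sigma}, \eqref{eq:boot} and \eqref{eq:sets}.
\end{proof}

\begin{lemma}[Slope of the threshold function]\label{lem:slope}
In the setting of Step 1, let $C'$ be a constant and let $y\in B_R$ satisfy $|T(y)-s|\le C'\sigma$. For small $\eta$, the following holds with $C$ independent of $D$.
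\begin{itemize}
\item[(i)] If $\|x-y\|\le C'\sigma$, then $\Phi_s(y)-\Phi_s(x)\le\|x-y\|+C\sigma\omega(\sigma)$.
\item[(ii)] If $0<r\le C'\sigma$, there is $x\in B_r(y)$ such that $x\in K$ or $\Phi_s(y)-\Phi_s(x)\ge r-C\sigma\omega(\sigma)$.
\end{itemize}
\end{lemma}

\begin{proof}
For $\|x-y\|\le C'\sigma$, both $T(x)$ and $T(y)$ are within $C\sigma$ of $s$. They are thus less than $t^*$, and $x,y\in B_{R-2}$. With $Z=U_{T(x)}-U_s-W_s$, we have
\begin{equation}\label{eq:slope}
\Phi_s(y)-\Phi_s(x)=U(T(y),y)-U(T(x),y)+Z(y)-Z(x),
\end{equation}
and $|Z(y)-Z(x)|\le C\sigma\omega(\sigma)$ by \eqref{eq:R3} and \eqref{eq:boot}. By \eqref{eq:R3}, Lemma \ref{lem:huygens} applies with $\zeta_0=C\omega(\sigma)$ on every time interval of length at most $C'\sigma/m$.

For (i), we may assume that $T(x)<T(y)$. For $q\in[T(x),T(y))$, we have $y\notin A_q$ and $\rho_{T(x)}(y)\le\|x-y\|$. So $U(q,y)-U(T(x),y)\le(1+\zeta_0)\|x-y\|$. Let $q\uparrow T(y)$ and use \eqref{eq:slope}.

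For (ii), let $q\ge0$ be minimal such that $U(T(y),y)-U(q,y)\le(1-\zeta_0)r$. Then $T(y)-q\le r/m$, and Lemma \ref{lem:huygens} gives $x\in A_q\cap B_r(y)$. If $q=0$, then $x\in K$. Otherwise, equality holds in the definition of $q$. Since $T(x)\le q$, the claim follows from \eqref{eq:slope}.
\end{proof}

\section{Convergence of the particle systems}\label{sec:lattice}

We keep the solution $(u,A)$ and the time $t_*$ from Section \ref{sec:stability}. For $\kappa=0$, the volume $v(t):=|A_t\setminus K|$ is Lipschitz and strictly increasing by \eqref{eq:R2}. We then run the single-particle model in continuous time by setting $\sA_t:=\sA_{[n(t)]}$, where $n(\cdot)$ is an independent Poisson process with $\E n(t)=\eps^{-d}v(t)$.

We say that an event holds \emph{with high probability} if its probability is at least $1-\exp(-\eps^{-c})$ for some $c>0$ and all small $\eps$.

\subsection{A threshold representation}

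Let $\Delta_\eps$ be the generator of the walk that jumps to each neighbour at rate $\eps^{-2}$. Let $P^\eps_s$ be its semigroup, and define $\G^\eps$ by \eqref{eq:G} with $P^\eps$ in place of $P$. For finite $\sA\subset\Lat$, put
\[
\mathcal S_\sA\phi(y):=\eps^{-1}\one_\sA(y)\sum_{x\sim y,\ x\notin\sA}\phi(x).
\]
By the \emph{history}, we mean the record of which edges have fired and when.

\begin{prop}[Firing rates]\label{prop:rates}
There is a field $u^\eps\ge0$ on $[0,t_*]\times\Lat$, adapted to the history, such that in the filtration of the history each boundary edge $(x,y)$ fires at rate $\eps^{-1}u^\eps(t,x)$. With $U^\eps_t=\int_0^tu^\eps_s\di s$ and $g_t=\int_0^t\mathcal S_{\sA_s}u^\eps_s\di s$, we have
\begin{equation}\label{eq:latticefield}
U^\eps=c^\eps(t)-\G^\eps g,
\end{equation}
where $c^\eps(t)=\lambda t$ if $\kappa=1$, and $c^\eps(t)=U^\eps(t,0)$ if $\kappa=0$. For $\kappa=1$, given the history up to time $t$, the $N_t(x)$ are independent Poisson variables with means $u^\eps(t,x)\le\lambda$. For $\kappa=0$, we have $\eps^d\sum_yg_t(y)=v(t)$.
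\end{prop}

\begin{proof}
Let $\kappa=1$. Sample the full trajectories of all walkers in advance, and mark each jump independently with probability $\eps$. The marked trajectories form a Poisson process. Given a history up to time $t$, call a trajectory \emph{compatible} if it makes no marked jump along a boundary edge of $\sA_{s-}$ at any time $s\le t$. Let $u^\eps(t,x)$ be the intensity of the compatible trajectories located at $x$ at time $t$. Then $u^\eps\le\lambda$, and the forward equation reads
\[
\partial_tu^\eps=\Delta_\eps u^\eps-\mathcal S_{\sA_t}u^\eps,\qquad u^\eps_0=\lambda .
\]
Integrating in time gives \eqref{eq:latticefield}.

Suppose that, given the history up to the $k$th firing, the surviving trajectories are Poisson, with the original intensity restricted to the compatible ones. This holds for $k=0$. Freeze the aggregate, and label each survivor by the time and the edge of its next marked jump along a boundary edge. The labels with edge $(x,y)$ form a Poisson process of intensity $\eps^{-1}u^\eps(t,x)\di t$, and the earliest label gives the next firing. Restrictions of a Poisson process to disjoint sets are independent. Hence, given the earliest label, or given that there is none up to time $t$, the trajectories with later labels are again Poisson with the restricted intensity. This closes the induction. The total firing rate is at most $2d\lambda\eps^{-1}\#\sA_t$, so there is no explosion.

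Let $\kappa=0$, and fix a finite set $\sA\neq\emptyset$. For a walker with generator $\Delta_\eps$ started at $z$, the probability of firing $(x,y)$ is $\eps^{-1}$ times the expected time spent at $x$ before removal. Let $G_z(x)$ be this expected time, divided by $\eps^d$ times the probability of firing some edge. Then the conditional probability of firing $(x,y)$ is $\eps^{d-1}G_z(x)$, and $\Delta_\eps G_z=\mathcal S_\sA G_z$ off $z$. The equation gives $(1-\eps)G_z(x)\le2dG_z(y)$ for $x\sim y\ne z$. Together with the normalisation, this makes $G_z$ locally bounded as $|z|\to\infty$.

Choose a subsequential limit $G_\sA\ge0$. It solves $\Delta_\eps G_\sA=\mathcal S_\sA G_\sA$ on $\Lat$, it satisfies $\eps^d\sum\mathcal S_\sA G_\sA=1$, and the walker from infinity fires $(x,y)$ with probability $\eps^{d-1}G_\sA(x)$. The function $G_\sA+\G^\eps(\mathcal S_\sA G_\sA)$ is discrete harmonic and bounded below by $-C\log(2+\|x\|)$. By the Harnack inequality and the difference estimates \cite[Ch.~6]{LL10}, it is constant. So $u^\eps(t,\cdot):=v'(t)G_{\sA_t}$ has the required properties.
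\end{proof}

Give the edges of $\Lat$ independent standard exponential weights $\xi_{xy}$, and let $T^\eps(x)$ be the time at which $x$ joins the aggregate. Between firings, $u^\eps$ is a deterministic function of time and the past. We can therefore construct a history recursively by letting a boundary edge $(x,y)$ fire when $U^\eps(t,x)-U^\eps(T^\eps(y),x)$ reaches $\eps\xi_{xy}$. By the lack of memory of the exponential law, this history has the rates of Proposition \ref{prop:rates}, and hence the correct law. In this realisation, for neighbours $x$ and $y$,
\begin{equation}\label{eq:threshold}
U^\eps(q',x)-U^\eps(q,x)\le\eps\xi_{xy}\qquad\text{whenever }T^\eps(y)\le q\le q'\le T^\eps(x).
\end{equation}
Moreover, every added site $x$ has a \emph{parent} $y\sim x$, with $T^\eps(y)<T^\eps(x)$, for which equality holds at $q=T^\eps(y)$ and $q'=T^\eps(x)$.

\subsection{The particle systems are approximate solutions}

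We extend $U^\eps$ to $\R^d$ by multilinear interpolation, and we set $\eta=\eps^{1/(20d)}$.

\begin{prop}[Consistency]\label{prop:consistent}
With high probability, $(U^\eps,A^\eps)$ is an $\eta$-solution.
\end{prop}

\begin{proof}
Condition (A0) holds by construction. Conditions (A2) and (A1) are the content of the next two lemmas.
\end{proof}

\begin{lemma}[Lattice Huygens principle]\label{lem:latticehuygens}
If $c_H=c_H(d)$ is small enough, then $(U^\eps,A^\eps)$ satisfies \textup{(A2)} with high probability.
\end{lemma}

\begin{proof}
Write $\xi(\Gamma)$ for the weight of a path $\Gamma$, and $\mathcal T$ for the passage time on $\Lat$. By \eqref{eq:fpp} and a union bound, with high probability,
\begin{equation}\label{eq:G1}
\bigl|\eps\mathcal T(x,y)-\|x-y\|\bigr|\le\eps^{1/3}\qquad\text{for all }x,y\in\Lat\cap B_R.
\end{equation}
A given self-avoiding path with $n$ edges has weight below $cn$ with probability at most $(cn)^n/n!\le(ec)^n$. Take $c=1/(4de)$ and sum over all such paths with $n\ge\eps^{-1/2}$. With high probability, every self-avoiding path $\Gamma$ that has $n$ edges and starts in $B_R$ then satisfies
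\begin{equation}\label{eq:G2}
\eps n\le C\eps\xi(\Gamma)+\eps^{1/2}.
\end{equation}
We work on these two events. The constants in this proof depend only on $d$.

Let $s,t,y,\tilde a,\zeta$ be as in (A2), and put $Z_q=U^\eps_q-U^\eps_s\ge0$. Consider a self-avoiding path $\Gamma=(x_0,\dots,x_n)$ in $B_R$ and times $s\le q_0\le\dots\le q_n\le t$. Summation by parts and \eqref{eq:G2} give
\begin{equation}\label{eq:sbp}
\Bigl|\sum_{i=1}^n\bigl(Z(q_i,x_i)-Z(q_{i-1},x_i)\bigr)-Z(q_n,x_n)+Z(q_0,x_0)\Bigr|\le C\zeta\eps\xi(\Gamma)+C\eps^{1/2}.
\end{equation}

Suppose that $y\in A^\eps_t\setminus A^\eps_s$, and let $y'\in\sA_t\setminus\sA_s$ be a site whose cube contains $y$. Follow the parents from $y'$, and stop just before entering $\sA_s$ or leaving $B_R$. In reverse order, this gives a path $\Gamma=(x_0,\dots,x_n=y')$. With $q_i=T^\eps(x_i)\in(s,t]$, the sum in \eqref{eq:sbp} equals $\eps\xi(\Gamma)$, while $Z(q_n,y')\le\tilde a+C\eps$. If $c_H$ is small, \eqref{eq:G1} and \eqref{eq:sbp} yield
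\[
\|x_0-y'\|\le\eps\xi(\Gamma)+\eps^{1/3}\le(1+C\zeta)\tilde a+C\eps^{1/3}<1/2 .
\]
So the parent of $x_0$ lies in $B_R$, and therefore in $\sA_s$. Thus $\tilde\rho_s(y)\le\tilde a+C\zeta\tilde a+C\eps^{1/3}$.

Conversely, suppose that $y\notin A^\eps_t$ and $\tilde\rho_s(y)\le\tilde a$. Let $y'\notin\sA_t$ be a site whose cube contains $y$. By \eqref{eq:G1}, there is a self-avoiding path $\Gamma=(x_0,\dots,x_n=y')$ with $x_0\in\sA_s$ and $\eps\xi(\Gamma)\le\tilde\rho_s(y)+C\eps^{1/3}$. By \eqref{eq:G2}, it stays in $B_R$ if $c_H$ is small. Set $q_0=s$ and $q_i=t\wedge(q_{i-1}\vee T^\eps(x_i))$, so that $q_n=t$. If $q_i>q_{i-1}$, then $T^\eps(x_{i-1})\le q_{i-1}<q_i\le T^\eps(x_i)$. By \eqref{eq:threshold}, the sum in \eqref{eq:sbp} is therefore at most $\eps\xi(\Gamma)$. This gives $\tilde a\le\tilde\rho_s(y)+C\zeta\tilde a+C\eps^{1/3}$.

Both implications of (A2) follow once $c_H\le1/C$ and $C\eps^{1/3}<\eta$.
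\end{proof}

\begin{lemma}[Lattice field equation]\label{lem:latticefield}
With high probability, $(U^\eps,A^\eps)$ satisfies \textup{(A1)}, and $\chi^\eps_t:=\one_{A^\eps_t\setminus K}$ satisfies
\begin{equation}\label{eq:weakclose}
\Bigl|\eps^d\sum_yg_t(y)\phi(y)-\int\chi^\eps_t\phi\Bigr|\le C\eps^{1/4}\|\phi\|_{W^{1,\infty}(\R^d)}
\end{equation}
for all $\phi\in W^{1,\infty}(\R^d)$ and all $t\le t_*$ such that $A^\eps_t\subset B_{R-2}$.
\end{lemma}

\begin{proof}
Let $F_t(y)\le2d$ be the number of edges of the form $(x,y)$ that have fired by time $t$. By Proposition \ref{prop:rates}, its compensator is $g_t(y)$. For a finite set $Q$, write $F_t(Q)$ and $g_t(Q)$ for the sums over $Q$. No two edges fire together, so
\[
(1+b)^{F_t(Q)}e^{-bg_t(Q)}
\]
is a positive local martingale for each $b>-1$. It ever exceeds $e^z$ with probability at most $e^{-z}$.

First take $Q=\{y\}$, $b=-1/2$ and $z=\eps^{-1/(16d)}$. With high probability, we get $g\le C\eps^{-1/(16d)}$ on $[0,t_*]\times B_R$. Next, partition $\Lat$ into cubic blocks $Q$ of $\#Q=\lceil\eps^{-1/2}\rceil^d\ge\eps^{-1}$ sites. Take $b=\pm(\#Q)^{-1/4}$ and $z=(\#Q)^{1/2}$, and use $\log(1+b)\ge b-b^2$. With high probability, for all blocks meeting $B_R$ and all $t\le t_*$,
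\[
|F_t(Q)-g_t(Q)|\le(1+2d)(\#Q)^{3/4}\le C\eps^{1/4}\#Q .
\]
Now suppose that $A^\eps_t\subset B_{R-2}$, so that $F_q$ and $g_q$ are supported in $B_R$ for $q\le t$. The blocks have diameter $O(\eps^{1/2})$. The function $F_t$ arises from $\one_{\sA_t\setminus\sA_0}$ by moving each unit of mass by one lattice step. Also, $|A^\eps_0\setminus K|\le C\eps$ by Assumption \ref{ass}. Together, these facts give \eqref{eq:weakclose}. For $\kappa=0$, the choice $\phi=1$ gives the volume condition in (A1), since $\eta^d=\eps^{1/20}$.

Let $\nabla^\eps$ be a lattice difference quotient in a coordinate direction. We use two standard facts about the transition probabilities $p^\eps_s$. They are products of unimodal one-dimensional kernels, so $\sum_x|\nabla^\eps p^\eps_s(x)|\le Cs^{-1/2}$. Moreover, the local limit theorem \cite[Sect.~2.1]{LL10} states that $|\eps^{-d}p^\eps_s-p_s|\le C\eps^2s^{-(d+2)/2}$ on $\Lat$ for $s\ge\eps^2$. Applying \eqref{eq:weakclose} to translates of $\nabla^\eps p_s$, we obtain, on $\Lat$ and for $q\le t$,
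\[
|\nabla^\eps P^\eps_sg_q-\nabla^\eps P_s\chi^\eps_q|\le
\begin{cases}
C\eps^{-1/(16d)}s^{-1/2},&s>0,\\
C\eps^{1/4}\bigl(s^{-(d+1)/2}+s^{-(d+2)/2}\bigr),&s\ge\eps^2 .
\end{cases}
\]
Integrate in $s$, using the first bound for $s\le\eps^{1/(4d)}$ and the second one beyond. This gives
\[
|\nabla^\eps(\G^\eps g-\G\chi^\eps)(t,\cdot)|\le C\eps^{1/(16d)}+C\eps^{1/8}\le C\eps^{1/(16d)}\quad\text{on }\Lat .
\]
The same bound holds on $\Lat\cap B_{R+1}$ without $\nabla^\eps$. For $\kappa=0$, this is because both potentials vanish at the origin. For $\kappa=1$, only $s\le t_*$ contributes, and there the two estimates above also hold without $\nabla^\eps$.

Finally, the partial derivatives of a multilinear interpolant are convex combinations of difference quotients. Since $\chi^\eps$ is bounded by one and supported in $B_R$, the gradient of $\G\chi^\eps(t,\cdot)$ is bounded in $C^{1/2}$. So $\G\chi^\eps(t,\cdot)$ is within $C\eps^{1/2}$ of its own interpolant in $W^{1,\infty}(B_R)$. In view of \eqref{eq:latticefield} and the choice of $\eta$, this proves (A1).
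\end{proof}

\subsection{Proof of Theorems \ref{thm:wp}, \ref{thm:multi} and \ref{thm:single}}

\emph{Theorem \ref{thm:wp}.} Existence and \eqref{eq:layer} are given by Proposition \ref{prop:exist}, and the dependence of $\ell$ by Proposition \ref{prop:harnack}. Let $(\tilde u,\tilde A)$ be any weak solution on a compact time interval. It satisfies (A2) with $\eta=0$ by Lemma \ref{lem:huygens}.

For $\kappa=1$, the map $t\mapsto\tilde U_t$ is continuous in $W^{1,\infty}$ by \eqref{eq:weak}, because $\nabla p_s(x)$ is integrable over bounded time strips. So $(\tilde U,\tilde A)$ is an $\eta$-solution for every $\eta>0$, relative to a regular solution with a longer time horizon. Theorem \ref{thm:stability} and the Hausdorff continuity of $A$ give $\tilde A=A$, and then \eqref{eq:weak} gives $\tilde U=U$. Furthermore, for almost every $t$,
\begin{equation}\label{eq:u}
u_t=\lambda-\chi_t+\Delta U_t
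\end{equation}
in the sense of distributions. The right-hand side is continuous in $t$, and the functions $u_t$ are bounded and equicontinuous. Hence $u$ has a jointly continuous version.

For $\kappa=0$, the volume $\tilde v(t)=|\tilde A_t\setminus K|$ is continuous, because $\tilde\chi_t=\Delta\tilde U_t$. So $\tilde\chi$ is continuous in $L^1$, and $\tilde U$ is continuous in $W^{1,\infty}_{\mathrm{loc}}$. The volume is strictly increasing, because each $\tilde u_t$ has a positive minimum on every ball. Take a regular solution that reaches a larger volume, and reparametrise $(\tilde U,\tilde A)$ by $\tilde v^{-1}\circ v$. This continuous time change preserves (A0), (A2) and \eqref{eq:weak}, and it makes the volumes equal. Theorem \ref{thm:stability} then shows that $\tilde A$ and $A$ agree at equal volumes. This defines $(\mathcal A_v)_{v\geq 0}$.

\medskip\noindent
\emph{Theorem \ref{thm:multi}.} Take $t^*=t_*+1$, and take $R$ so large that $\varphi$ is supported in $B_{R-1}$. By Proposition \ref{prop:consistent} and Theorem \ref{thm:stability}, there is $\beta'>0$ such that, with high probability,
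\begin{equation}\label{eq:final}
A_{t-\eps^{\beta'}}\subset A^\eps_t\subset A_{t+\eps^{\beta'}}\quad\text{and}\quad\sup_{B_R}|U^\eps_t-U_t|\le\eps^{\beta'}\qquad\text{for all }t\le t_*,
\end{equation}
and \eqref{eq:weakclose} holds for all $t\le t_*$. These events depend only on the history, so they also hold with high probability for the original particle system. On them, comparing $u^\eps_t=\lambda-g_t+\Delta_\eps U^\eps_t$ with \eqref{eq:u}, and using \eqref{eq:R2}, gives
\[
\Bigl|\eps^d\sum_xu^\eps(t,x)\varphi(x)-\int u_t\varphi\Bigr|\le C(\eps^{\beta'}+\eps^{1/4})\qquad\text{for all }t\le t_* .
\]
By the conditional Poisson law and a Chernoff bound, $|\eps^d\sum_x(N_t(x)-u^\eps(t,x))\varphi(x)|\le\eps^{1/2}$ with high probability, simultaneously for all $t$ in a grid of mesh $\eps^{d+2}$. Between consecutive grid times, the number of pre-sampled trajectories that jump from or to a site in the support of $\varphi$ is Poisson with bounded mean. With high probability, all these numbers are at most $\eps^{-1}$, and then $\eps^d\sum_xN_t(x)\varphi(x)$ varies by $O(\eps)$ between grid times. Since $t\mapsto\int u_t\varphi$ is Lipschitz by \eqref{eq:u} and \eqref{eq:R2}, the theorem follows for small enough $\beta$.

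\medskip\noindent
\emph{Theorem \ref{thm:single}.} Choose a regular solution and $t_*<t^*$ with $v(t_*)>v_*$. As above, \eqref{eq:final} and \eqref{eq:weakclose} hold with high probability. Taking $\phi=1$ in the latter gives $|\eps^dn(t)-v(t)|\le C\eps^{1/4}$ on $[0,t_*]$. Hence every $n\le v_*\eps^{-d}$ equals $n(t)$ for some $t\le t_*$. Since $A_t=\mathcal A_{v(t)}$ and $v$ is Lipschitz, \eqref{eq:final} yields the stated inclusions for small enough $\beta$.\qed

\end{document}
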